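\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Half}{\mathbb{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{setting}[thm]{Setting}
\numberwithin{equation}{section}

\begin{document}

\title[Reshetnyak's theorem at the critical exponents]{Values of finite distortion: Reshetnyak's theorem at the critical exponents}
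\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kangasniemi, Onninen, and Zhu proved a single-value Reshetnyak's theorem for $W^{1,n}_\loc$-solutions of
\[
 |Df|^n\le K\det Df+\Sigma\,|f-y_0|^n
\]
with $K\in L^p_\loc$ and $\Sigma/K\in L^q_\loc$, where $p>n-1$ and $p^{-1}+q^{-1}<1$. We extend it to both borderlines, $p=n-1$ and $p^{-1}+q^{-1}=1$, with optimal logarithmic corrections. The first condition can be weakened to
\[
 K\in L^{n-1}(\log L)^{n-2}(\log\log L)^{n-2}
\]
locally. For $n\ge3$ this is new even when $\Sigma\equiv0$, none of the three exponents can be lowered, and an integral test gives the exact threshold. We also construct, for every $n\ge3$, a nonconstant Lipschitz mapping of finite distortion with $K\in L^{n-1}$ that is not open. This disproves the openness part of the Iwaniec--\v Sver\'ak conjecture.
\end{abstract}

\maketitle

\section{Introduction}

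Throughout, $n\ge2$ and $\Omega$ is a domain in $\R^n$. By a \emph{mapping of finite distortion} we mean a solution $f\in W^{1,n}_\loc(\Omega,\R^n)$ of
\[
 |Df(x)|^n\le K(x)J_f(x)\qquad\text{for a.e.\ }x\in\Omega,
\]
where $K\colon\Omega\to[1,\infty)$ is measurable, $|Df|$ is the operator norm, and $J_f=\det Df$. When $K$ is bounded, nonconstant solutions are open and discrete by Reshetnyak's theorem \cite{Re}. Iwaniec and \v Sver\'ak \cite{IS} showed that $K\in L^1_\loc$ is enough in the plane, and conjectured that $K\in L^{n-1}_\loc$ is enough in general. An example of Ball \cite{Ba} rules out smaller exponents.

Manfredi and Villamor \cite{MV} settled the range $K\in L^p_\loc$, $p>n-1$, and Bj\"orn \cite{Bj} extended their theorem to certain Orlicz classes. At $p=n-1$ the conclusion holds under additional topological assumptions \cite{HM,HK}. Without them discreteness fails for $n\ge3$: Hencl and Rajala \cite{HR} found a Lipschitz map with $K\in L^{n-1}$ that collapses a segment.

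This leaves two questions for $n\ge3$. The first is where the threshold lies. On the scale $L^{n-1}\log^\alpha L$, the best bounds known to us are that $\alpha>n(n-2)$ is sufficient \cite{Bj} and $\alpha<n-2$ is not \cite{HR}. The second is whether $K\in L^{n-1}_\loc$ at least implies openness; see Dutta and Schl\"omerkemper \cite{DS} for a recent partial result. We answer both questions, the first in a more general setting.

\subsection{Values of finite distortion}

\begin{defn}[\cite{DKO,KOZ}]
Let $K\colon\Omega\to[1,\infty)$ and $\Sigma\colon\Omega\to[0,\infty)$ be measurable. A point $y_0\in\R^n$ is a \emph{value of finite distortion} of $f\in W^{1,n}_\loc(\Omega,\R^n)$, with data $(K,\Sigma)$, if
\begin{equation}\label{eq:value}
 |Df|^n\le KJ_f+\Sigma\,|f-y_0|^n\qquad\text{a.e.\ in }\Omega.
\end{equation}
We always write $A=\Sigma/K$.
\end{defn}

For constant $K$ and $\Sigma\in L^{1+\eps}_\loc$, Kangasniemi and Onninen \cite{KO1} proved that the conclusions of Reshetnyak's theorem hold at the single value $y_0$. Kangasniemi, Onninen, and Zhu \cite[Theorem 1.2]{KOZ} obtained the same conclusions when
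\begin{equation}\label{eq:old}
 K\in L^p_\loc(\Omega),\qquad A\in L^q_\loc(\Omega),\qquad p>n-1,\qquad p^{-1}+q^{-1}<1.
\end{equation}
On the Lebesgue scale, both inequalities in \eqref{eq:old} have to be strict.

\subsection{Reshetnyak's theorem at the critical exponents}

Put $L_1(t)=\log(e+t)$ and $L_2(t)=\log(e+L_1(t))$. A \emph{gauge} is a non-increasing function $\omega\colon[1,\infty)\to(0,\infty)$ for which $t\omega(t)$ is non-decreasing. For $n\ge3$ we set
\[
 \Phi_\omega(t)=t^{n-1}L_1(t)^{n-2}L_2(t)^{n-2}\,\omega(L_2(t)),
\]
and for $n=2$ we set $\Phi_\omega(t)=t$. The condition $p>n-1$ will be replaced by the local integrability of $\Phi_\omega(K)$ for a gauge with
\begin{equation}\label{eq:div}
 \int_1^\infty\frac{\omega(t)}{t}\,dt=\infty .
\end{equation}
The basic case is $\omega\equiv1$. To replace the condition $p^{-1}+q^{-1}<1$, we define for bounded open $U\subset\Omega$ and $\mu>0$
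\[
 I_\mu(U)=\int_0^{|U|}(K\one_U)^*(s)\,(A\one_U)^*(s)\,\log^\mu\frac{e|U|}{s}\,ds ,
\]
where $g^*$ is the non-increasing rearrangement of $g$.

\begin{thm}\label{thm:main}
Let $y_0$ be a value of finite distortion of $f\in W^{1,n}_\loc(\Omega,\R^n)$ with data $(K,\Sigma)$. Assume that
\begin{enumerate}
\item[(H1)] $\Phi_\omega(K)\in L^1_\loc(\Omega)$ for some gauge $\omega$ satisfying \eqref{eq:div};
\item[(H2)] there is $\mu>n-1$ such that $I_\mu(B)<\infty$ for all balls $B\Subset\Omega$.
\end{enumerate}
Then $f$ has a continuous representative. Unless it is identically $y_0$, it has the following properties:
\begin{itemize}
\item the set $f^{-1}\{y_0\}$ is discrete;
\item the local index of $f$ is positive at each point of $f^{-1}\{y_0\}$;
\item $f$ maps each neighborhood of such a point onto a neighborhood of $y_0$.
\end{itemize}
\end{thm}

By H\"older's inequality, \eqref{eq:old} implies (H1) and (H2). Recall also that, for $1\le p<\infty$ and $a\ge0$, we have $g\in L^p\log^aL(B)$ if and only if $\int_0^{|B|}g^*(s)^p\log^a(e|B|/s)\,ds<\infty$, and that exponentially integrable functions satisfy $g^*(s)\le C\log(e|B|/s)$; see \cite[Chapter 4]{BS}. H\"older's inequality then gives the following borderline cases.

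\begin{cor}\label{cor:cases}
The conclusions of Theorem \ref{thm:main} hold if, locally in $\Omega$, the data satisfy one of the following conditions, where $a,b\ge0$.
\begin{enumerate}
\item[(a)] $n\ge3$, $K^{n-1}(L_1(K)L_2(K))^{n-2}\in L^1$, and $A\in L^q$ with $q>\frac{n-1}{n-2}$.
\item[(b)] $K\in L^p\log^aL$ and $A\in L^q\log^bL$, where $n-1<p<\infty$, $\frac1p+\frac1q=1$, and $\frac ap+\frac bq>n-1$.
\item[(c)] $K\in L^\infty$ and $A\in L\log^bL$ with $b>n-1$.
\item[(d)] $e^{cK}\in L^1$ for some $c>0$, and $A\in L\log^bL$ with $b>n$.
\item[(e)] $n=2$, $K\in L\log^aL$ with $a>1$, and $A\in L^\infty$.
\end{enumerate}
\end{cor}

In each case the last inequality cannot be relaxed to an equality, and neither can $\mu>n-1$ in (H2); see Example \ref{ex:mu}.

\subsection{Sharpness and the failure of openness}

The double logarithm in (H1) is needed already when $\Sigma\equiv0$. In the next two theorems, $\Omega_0=\{(x,z)\in\R^{n-1}\times\R:|x|<r_0,\ 1<z<2\}$ with a small $r_0=r_0(n)$.

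\begin{thm}\label{thm:collapse}
For $n\ge3$ there is a Lipschitz map $f\colon\Omega_0\to\R^n$ with $J_f>0$ a.e.\ that vanishes on the segment $\{0\}\times(1,2)$ and has finite distortion with
\[
 K(x,z)=\frac{C}{|x|\,\log(1/|x|)\,\log\log(1/|x|)} .
\]
\end{thm}

In particular, $K\in L^{n-1}\log^{n-2}L$ does not imply discreteness. Theorems \ref{thm:main} and \ref{thm:collapse} together give an exact criterion.

\begin{cor}\label{cor:test}
Let $n\ge3$ and let $\omega$ be a gauge. All nonconstant mappings of finite distortion with $\Phi_\omega(K)\in L^1_\loc$ on domains of $\R^n$ are open and discrete if and only if \eqref{eq:div} holds.
\end{cor}

Our last result, with $\alpha=0$, disproves the openness part of the Iwaniec--\v Sver\'ak conjecture.

\begin{thm}\label{thm:notopen}
For $n\ge3$ there is a Lipschitz mapping of finite distortion $f\colon\Omega_0\to\R^n$, with $J_f>0$ a.e.\ and
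\[
 K\in L^{n-1}\log^\alpha L(\Omega_0)\qquad\text{for all }0\le\alpha<n-2,
\]
that attains the value $0$ and omits a sequence of values converging to $0$. In particular, $f$ is not open.
\end{thm}

We do not decide whether openness alone, without discreteness, holds in the narrow range between Theorem \ref{thm:notopen} and (H1), for instance when $K\in L^{n-1}\log^{n-2}L$.

\subsection{Methods}

As in \cite{KO1,KOZ}, we first show that $f^{-1}\{y_0\}$ is totally disconnected, and then that the degree is positive. For the second step we refine the superlevel set method of \cite{KO2} and \cite[Proposition 3.1]{KOZ} by a rearrangement argument.

The main work is in the first step. The usual approach \cite{MV,OZ,KOZ} rests on one energy estimate for $v=\log\log(1/|f-y_0|)$. We use a family of energies $E(t,s)$, indexed by a level $t$ of $v$ and a radius $s$. If the sphere of radius $s$ meets $f^{-1}\{y_0\}$, then $E(t,\cdot)$ grows very quickly at $s$ for a fixed proportion of the levels. Averaging the $s$-derivative of $\sqrt{\log(M/E)}$ over $t$, with $M$ a constant, shows that this can occur only for a null set of radii. The H\"older continuity of $f$ on almost every sphere is essential here. A related use of H\"older estimates at zeros appears in Hencl and Mal\'y \cite{HM}, and Sobolev inequalities on spheres are also central to the work of Bella and Sch\"affner \cite{BeS} on degenerate elliptic equations.

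Both counterexamples use the reflection principle of the Zorich map \cite{Zo}, and have unbounded multiplicity near a collapsed segment, as in \cite{HR}. For Theorem \ref{thm:collapse} we let the mesh of the reflection pattern vary, which is an elementary instance of the deformations used by Rickman \cite{Ri} and by Drasin and Pankka \cite{DP}. For Theorem \ref{thm:notopen} we replace the Zorich beam by a comb, with one tooth for each omitted value.

\section{Preliminaries}

From now on $y_0=0$. On the set $\{f\ne0\}$, inequality \eqref{eq:value} then reads
\begin{equation}\label{eq:log}
 \frac{|Df|^n}{K|f|^n}\le\frac{J_f}{|f|^n}+A .
\end{equation}
When a center $x_0$ is fixed, we write $B_s=B(x_0,s)$ and $S_s=\partial B_s$. Integrals over spheres are taken with respect to $\cH^{n-1}$, and $\nu$ denotes the normalized surface measure. The symbols $\lesssim$ and $\approx$ indicate inequalities up to positive constants.

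\subsection{Estimates on spheres}

\begin{lem}\label{lem:spheres}
Let $f\in W^{1,n}_\loc(\Omega,\R^n)$ and $B_R\Subset\Omega$. Almost every $s\in(0,R)$ is \emph{regular} in the following sense. The trace of $f$ on $S_s$ belongs to $W^{1,n}(S_s,\R^n)$, its derivative is bounded by $|Df|\in L^n(S_s)$, it is $1/n$-H\"older continuous, and
\begin{equation}\label{eq:osc}
 (\osc_{S_s}f)^n\le C(n)\,s\int_{S_s}|Df|^n .
\end{equation}
Moreover, for every $X\in C^1(\R^n,\R^n)$ with bounded divergence,
\begin{equation}\label{eq:stokes}
 \Big|\int_{B_s}(\dv X)(f)\,J_f\Big|\le\int_{S_s}|X(f)|\,|Df|^{n-1}.
\end{equation}
\end{lem}

\begin{proof}
Take mollifications $f_k$ with $\sum_k\|f_k-f\|^n_{W^{1,n}(B_R)}<\infty$. Then $f_k\to f$ a.e., and for a.e.\ $s$ both $f_k\to f$ and $Df_k\to Df$ in $L^n(S_s)$. Since $n>\dim S_s$, Morrey's inequality gives uniform convergence on $S_s$, the H\"older continuity, and \eqref{eq:osc}. Stokes' theorem gives \eqref{eq:stokes} for $f_k$, and we let $k\to\infty$.
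\end{proof}

We also need a standard consequence of Trudinger's inequality \cite{Tr}. Let $n\ge3$, let $S\subset\R^n$ be a sphere, and let $\zeta\in W^{1,n-1}(S)$ be nonconstant and vanish on a set of $\nu$-measure at least $1/2$. Then
\[
 \int_S\exp\Big(c(n)\big(|\zeta|/\|\nabla\zeta\|_{L^{n-1}(S)}\big)^{\frac{n-1}{n-2}}\Big)\,d\nu\le C(n).
\]
Hence, if $\nu\{\zeta\ge\Delta\}\ge e^{-\lambda}$ with $\Delta>0$ and $\lambda\ge1$, then
\begin{equation}\label{eq:trudinger}
 \Delta^{n-1}\le C(n)\,\lambda^{n-2}\int_S|\nabla\zeta|^{n-1}.
\end{equation}

\subsection{Rearrangements}\label{sec:rearr}

We use three standard facts about non-negative functions; see \cite[Chapter 2]{BS}. The first is the Hardy--Littlewood inequality $\int g_1g_2g_3\le\int_0^\infty g_1^*g_2^*g_3^*$, which follows from the layer cake formula. The second is that $\int_0^s(Tg)^*\le\int_0^sg^*$ whenever $T$ is a linear contraction of both $L^1$ and $L^\infty$. The third is Hardy's lemma: if $\int_0^sg_1\le\int_0^sg_2$ for all $s$, then $\int_0^\infty g_1h\le\int_0^\infty g_2h$ for all non-increasing $h\ge0$.

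Note that $I_\mu(U)$ increases with $U$, and that $\int_UA\le I_\mu(U)$ because $K\ge1$. Thus (H2) implies $A\in L^1_\loc(\Omega)$. It also implies that $I_\mu(B_s)\to0$ as $s\to0$.

\subsection{Degree theory and local index}

We refer to \cite{FG} for the topological degree of continuous maps. The local index at an isolated zero $x_0$ of $f$ is $\deg(f,0,B_s)$ for small $s$. Suppose that $f\in W^{1,n}_\loc(\Omega,\R^n)$ is continuous, $U\Subset\Omega$ is open, and $\eps=\min_{\partial U}|f|>0$. Then
\begin{equation}\label{eq:degree}
 \int_U\chi(f)J_f=\deg(f,0,U)\int_{\R^n}\chi\qquad\text{for all }\chi\in C_c(B(0,\eps)).
\end{equation}
Indeed, this is classical for smooth maps, and the mollifications of $f$ converge uniformly on $\overline U$ and in $W^{1,n}(U)$. We will not need the Lusin (N) -property.

\section{An $L^\infty$-estimate and continuity}

\begin{prop}\label{prop:Linfty}
Let $U\subset\Omega$ be bounded and open, and let $\mu>n-1$. Let $\varphi\in W^{1,1}(\R^n)$ be non-negative and vanish outside $U$. If
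\begin{equation}\label{eq:bands}
 \int_{\{a<\varphi<b\}}\frac{|\nabla\varphi|^n}{K}\le\int_{\{a<\varphi<b\}}A\qquad\text{whenever }0\le a<b<\infty,
\end{equation}
then $\|\varphi\|_{L^\infty}^n\le C(n,\mu)\,I_\mu(U)$.
\end{prop}

\begin{proof}
We may assume that $I_\mu(U)<\infty$ and that $A$ is not a.e.\ zero in $U$, so that $K,A\in L^1(U)$. For $k\ge0$ put
\[
 m_k=2^{-k}|U|,\qquad t_k=\inf\{t\ge0:|\{\varphi>t\}|\le m_k\},
\]
and let $E_k=\{t_k<\varphi<t_{k+1}\}$. Then $t_0=0$, $t_k\uparrow\|\varphi\|_{L^\infty}$, and $|E_k|\le|\{\varphi>t_k\}|\le m_k$. If $t_{k+1}>t_k$, then $|\{\varphi\ge t_{k+1}\}|\ge m_{k+1}$. We apply the Sobolev inequality to $\min((\varphi-t_k)^+,t_{k+1}-t_k)$, and then H\"older's inequality and \eqref{eq:bands}:
\[
 (t_{k+1}-t_k)\,m_k^{\frac{n-1}n}\lesssim\int_{E_k}|\nabla\varphi|
 \le\Big(\int_{E_k}A\Big)^{\frac1n}\Big(\int_{E_k}K\Big)^{\frac1n}m_k^{\frac{n-2}n}.
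\]
Since $\sum_k(k+1)^{-\mu/(n-1)}<\infty$, H\"older's inequality for sums gives
\[
 \|\varphi\|_{L^\infty}^n\lesssim\sum_k(k+1)^\mu(t_{k+1}-t_k)^n\lesssim\int_U w\,A\,TK,
\]
where
\[
 w=\sum_k(k+1)^\mu\one_{E_k},\qquad Tg=\sum_k\Big(\frac1{m_k}\int_{E_k}g\Big)\one_{E_k}.
\]
For $k\ge1$ we have $\{w>k^\mu\}\subset\{\varphi>t_k\}$, and hence $w^*(s)\lesssim\log^\mu(e|U|/s)$ for $0<s<|U|$. The operator $T$ is a contraction of $L^1(U)$ and of $L^\infty(U)$. The facts in Section \ref{sec:rearr} therefore yield
\[
 \int_Uw\,A\,TK\le\int_0^{|U|}w^*(A\one_U)^*(TK)^*\le\int_0^{|U|}w^*(A\one_U)^*(K\one_U)^*\lesssim I_\mu(U).\qedhere
\]
\end{proof}

The next statement was known for $p^{-1}+q^{-1}<1$ \cite{KO2}; see \cite{DKO} for bounded $K$.

\begin{cor}\label{cor:cont}
If $f\in W^{1,n}_\loc(\Omega,\R^n)$ satisfies \eqref{eq:value} and \textup{(H2)} holds, then $f$ has a continuous representative.
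\end{cor}

\begin{proof}
Fix $x_0\in\Omega$, a regular radius $s$, and $M>\max_{S_s}|f|$. For $\chi\in C_c((M,\infty))$, the field
\[
 X(y)=\frac{y}{|y|^n}\int_0^{|y|}\chi(r)\,\frac{dr}r
\]
vanishes on $f(S_s)$ and has divergence $\chi(|y|)|y|^{-n}$. By \eqref{eq:stokes}, the integral of $\chi(|f|)|f|^{-n}J_f$ over $B_s$ is zero. By dominated convergence, the same is true when $\chi$ is the indicator of a bounded open subinterval of $(M,\infty)$. In view of \eqref{eq:log}, the function $\varphi=\one_{B_s}\log^+(|f|/M)\in W^{1,n}(\R^n)$ satisfies \eqref{eq:bands}. Proposition \ref{prop:Linfty} shows that $|f|\le M_0$ a.e.\ in $B_s$ for some finite $M_0$.

Now $|Df|^n/K\le J_f+M_0^nA$ in $B_s$. Let $r<s$ be regular, and put $m=\max_{S_r}f_i$. We repeat the argument with $X(y)=e_i\int_{-\infty}^{y_i}\chi$, where $\chi\in C_c((m,\infty))$. It shows that $\one_{B_r}(f_i-m)^+$ satisfies \eqref{eq:bands} with $M_0^nA$ in place of $A$. The same applies to $-f_i$, and so
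\[
 \operatorname{ess\,osc}_{B_r}f_i\le\osc_{S_r}f+C(n,\mu)M_0\,I_\mu(B_r)^{1/n}.
\]
By \eqref{eq:osc} and the integrability of $|Df|^n$, there are regular radii $r\to0$ along which $\osc_{S_r}f\to0$. Thus the essential oscillation of $f$ vanishes at every point of $\Omega$, which proves the claim.
\end{proof}

\section{Disconnectedness of preimages}

The goal of this section is the following result. It requires no integrability of $A$ beyond $L^1_\loc$.

\begin{prop}\label{prop:light}
Let $f\in W^{1,n}_\loc(\Omega,\R^n)$ be continuous and not identically zero. Suppose that \eqref{eq:value} holds with $y_0=0$, that $K$ satisfies \textup{(H1)}, and that $A\in L^1_\loc(\Omega)$. If $f(x_0)=0$, then $f$ has no zeros on $\partial B(x_0,s)$ for almost every sufficiently small $s>0$.
\end{prop}

\begin{setting}\label{set}
Throughout this section we assume the hypotheses of Proposition \ref{prop:light}. Note that (H1) implies $K\in L^{n-1}_\loc(\Omega)$. Fix $R\le1$ so small that $B_R\Subset\Omega$, $\cH^{n-1}(S_R)\le1$, and $|f|<1/e$ on $\overline{B_R}$. In $B_R$ put
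\[
 u=\log\frac1{|f|},\qquad v=\log u,\qquad G=\frac{|Df|}{|f|\,u},
\]
with $u=v=\infty$ and $G=0$ at the zeros of $f$. Then $v>0$. Each truncation $\min(v,N)$ is a Lipschitz function of $f$, and its gradient is bounded by $G$, both in $B_R$ and on regular spheres. For $t\ge0$ and $0<s<R$, define
\begin{gather*}
 \gamma=n-\tfrac32,\qquad \psi_t=\min\big(1,e^{\gamma(v-t)}\big),\\
 E(t,s)=\int_{B_s}\psi_t\,\frac{G^n}K,\qquad F(t,s)=\int_{S_s}\psi_t\,G^{n-1}.
\end{gather*}
\end{setting}

\subsection{A family of Caccioppoli inequalities}

For $t=0$, the following is a form of the estimate in \cite{OZ} and \cite[Section 5]{KOZ}.

\begin{lem}\label{lem:cacc}
The set $f^{-1}\{0\}$ has measure zero, and $0<E(0,s)<\infty$ for $0<s<R$. For every regular $s$ and every $t\ge0$,
\begin{equation}\label{eq:cacc}
 E(t,s)\le2F(t,s)+e^{-\gamma t}\|A\|_{L^1(B_R)} .
\end{equation}
\end{lem}

\begin{proof}
Let $\chi_N(\tau)=\min(1,(N-\tau)^+)$ and
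\[
 w(\tau)=\chi_N(\tau)\,\tau^{-n}\min\big(1,(\tau e^{-t})^\gamma\big).
\]
Since $\tau^{3/2}w(\tau)$ is non-increasing, $\int_\tau^\infty w\le2\tau w(\tau)$. Also, $w(\tau)\le e^{-\gamma t}$ for $\tau\ge1$. Choose a compactly supported $C^1$ field $X$ with
\[
 X(y)=\frac y{|y|^n}\int_{\log(1/|y|)}^\infty w(\tau)\,d\tau\qquad\text{for }0<|y|\le1/e.
\]
It vanishes near the origin, and $\dv X=w(\log(1/|y|))|y|^{-n}$ in this range. We multiply \eqref{eq:log} by $w(u)$, integrate over $B_s$, and apply \eqref{eq:stokes}. The result is
\begin{equation}\label{eq:caccN}
 \int_{B_s}\chi_N(u)\psi_t\frac{G^n}K\le2\int_{S_s}\chi_N(u)\psi_tG^{n-1}+e^{-\gamma t}\|A\|_{L^1(B_R)}.
\end{equation}
Letting $N\to\infty$ gives \eqref{eq:cacc}.

Next take $t=0$, so that $\psi_t=1$, and let $E_N(s)$ be the left side of \eqref{eq:caccN}. It is finite and absolutely continuous on $[0,R]$. Put $Y_N=\int_0^R(R-s)^nE_N'(s)\,ds$. Integration by parts, \eqref{eq:caccN}, and H\"older's inequality give
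\[
 Y_N=n\int_0^R(R-s)^{n-1}E_N(s)\,ds\le2n\,Y_N^{\frac{n-1}n}\Big(\int_{B_R}K^{n-1}\Big)^{\frac1n}+\|A\|_{L^1(B_R)} .
\]
Hence $Y_N$ is bounded in $N$, and $E(0,s)<\infty$ for $s<R$. By H\"older's inequality, $G\in L^{n-1}(B_s)$.

The gradients of $\min(v,N)$ are thus bounded in $L^1(B_{R/2})$. By the Poincar\'e inequality, either $v=\infty$ a.e.\ or $v<\infty$ a.e.\ in $B_{R/2}$. This alternative holds near every zero of $f$, so the interior of $f^{-1}\{0\}$ is closed in $\Omega$. As $f\not\equiv0$, this interior is empty, and $f^{-1}\{0\}$ is a null set. Finally, $f$ is nonconstant in each $B_s$ because $f(x_0)=0$, and so $E(0,s)>0$.
\end{proof}

This already proves Proposition \ref{prop:light} for $n=2$. Indeed, on almost every circle $S_s$ the function $v$ is finite somewhere, and $\osc_{S_s}\min(v,N)\le\int_{S_s}G<\infty$ for all $N$. Hence $v$ is finite on all of $S_s$. For the rest of the section, let $n\ge3$.

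\subsection{The role of the divergence condition}

For integers $i\ge0$ and $0<s<R$, let
\[
 \kappa_i(s)=\exp(-e^i/2)+\int_{S_s\cap\{K^{n-1}>\exp(e^i/2)\}}K^{n-1}.
\]
Since $\cH^{n-1}(S_s)\le1$, we have
\begin{equation}\label{eq:kappa}
 \int_{S_s}K^{n-1}\le e\,\kappa_0(s),\qquad\text{and}\qquad\int_YK^{n-1}\le\kappa_i(s)
\end{equation}
whenever $Y\subset S_s$ and $\nu(Y)\le\exp(-e^i)$. For $j\ge1$ put
\[
 \eps_j(s)=\sum_{i=0}^je^{-(j-i)/4}e^{(n-2)i}\kappa_i(s),\qquad b_j(s)=j^{\frac12}\,\eps_j(s)^{\frac1{n-1}} .
\]

\begin{lem}\label{lem:sum}
There is a sequence $T_m\to\infty$ such that
\[
 T_m^{-1/2}\sum_{1\le j\le2T_m}b_j(s)\to0\qquad\text{for a.e.\ }s\in(0,R).
\]
\end{lem}

\begin{proof}
The function $\Theta(t)=t^{n-2}\omega(t)$ is non-decreasing and satisfies $\Theta(\lambda t)\le\lambda^{n-2}\Theta(t)$ for $\lambda\ge1$. Consequently
\[
 \sum_{j\ge1}\Theta(j)\,\eps_j(s)\lesssim\sum_{i\ge0}\Theta(i+1)e^{(n-2)i}\kappa_i(s).
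\]
A point $x$ contributes to the integral in $\kappa_i$ only if $e^i<2(n-1)\log K(x)$. The sum of $\Theta(i+1)e^{(n-2)i}$ over these $i$ is at most $CL_1(K(x))^{n-2}\Theta(L_2(K(x)))$. Therefore
\[
 \sum_{j\ge1}\Theta(j)\int_0^R\eps_j(s)\,ds\lesssim1+\int_{B_R}\Phi_\omega(K)<\infty .
\]
Let $\beta_j=j^{1/2}\int_0^Rb_j(s)\,ds>0$. As $R\le1$, we have $\beta_j^{n-1}\le j^{n-1}\int_0^R\eps_j$, and thus
\begin{equation}\label{eq:beta}
 \sum_{j\ge1}\beta_j^{n-1}\,\frac{\omega(j)}j<\infty .
\end{equation}

We claim that $\liminf_{N\to\infty}N^{-1/2}\sum_{j\le N}j^{-1/2}\beta_j=0$. If not, there is $c>0$ such that $\sum_{j\le N}j^{-1/2}(\beta_j-c)\ge0$ for every $N$. Write $W_N=\sum_{j\le N}\omega(j)/j$. Summation by parts against the non-increasing sequence $j^{-1/2}\omega(j)$, followed by H\"older's inequality and \eqref{eq:beta}, gives
\[
 c\,W_N\le\sum_{j\le N}\beta_j\frac{\omega(j)}j\lesssim W_N^{\frac{n-2}{n-1}} .
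\]
This is impossible, since $W_N\to\infty$ by \eqref{eq:div}.

By the claim, $N^{-1/2}\sum_{j\le N}b_j\to0$ in $L^1(0,R)$ along a subsequence. Along a further subsequence $N_m$ the convergence holds a.e., and we take $T_m=N_m/2$.
\end{proof}

\subsection{Spheres that contain a zero}

Fix $0<s_0<s_1<R$, and let $M=e\,E(0,s_1)$. For $t\ge0$ and $s_0\le s\le s_1$ we have
\begin{equation}\label{eq:trivial}
 0<e^{-\gamma t}E(0,s_0)\le E(t,s)\le M/e .
\end{equation}
Thus $H(t,s)=\big(\log(M/E(t,s))\big)^{1/2}$ is absolutely continuous in $s$, and
\[
 -\partial_sH=\frac{\partial_sE}{2EH}\ge0,\qquad\text{where}\quad\partial_sE(t,s)=\int_{S_s}\psi_t\frac{G^n}K .
\]
We use these formulas as the pointwise definitions of the two derivatives. The next lemma is the key estimate of the paper.

\begin{lem}\label{lem:slice}
For almost every $s\in(s_0,s_1)$ such that $f$ has a zero on $S_s$, there is $c_s>0$ with
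\[
 \int_0^T-\partial_sH(t,s)\,dt\ge c_s\,T^2\Big(\sum_{1\le j\le2T}b_j(s)\Big)^{-1}\qquad\text{for all large }T.
\]
\end{lem}

\begin{proof}
We may assume that $s$ is regular, that $K^{n-1}$ and $G^n/K$ are integrable over $S_s$, and that $v<\infty$ a.e.\ on $S_s$. We drop $s$ from the notation. Constants may depend on $s$ and on the data, but not on $t$, $j$, or $T$.

\emph{Step 1: the distribution of $v$.} For $j\ge1$ let
\[
 t_j=\inf\{t\ge0:\nu\{v>t\}\le\exp(-e^j)\}.
\]
These numbers are finite, $0<t_1\le t_2\le\cdots$, and
\begin{equation}\label{eq:tj}
 \nu\{v>t_j\}\le\exp(-e^j)\le\nu\{v\ge t_j\}.
\end{equation}
On $S_s$, the map $f$ is $1/n$-H\"older continuous and has a zero. Hence the set $\{v>t\}=\{|f|<\exp(-e^t)\}$ contains a cap of radius $c\exp(-ne^t)$, and $\nu\{v>t\}\gtrsim\exp(-n(n-1)e^t)$. Comparing this with \eqref{eq:tj}, we find that $j\le t_j+C$. The counting function $j(t)=\#\{i\ge1:t_i\le t\}$ therefore satisfies
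\begin{equation}\label{eq:count}
 j(t)\le t+C .
\end{equation}

\emph{Step 2: good levels.} Let $\theta=(n-\frac74)/\gamma$, so that $\frac12<\theta<1$. The function $g(t)=t-\theta j(t)$ has $g(0)=0$, and it has slope $1$ apart from a locally finite set of downward jumps. Call $t$ \emph{good} if $g(t)=\sup_{[0,t]}g$. The function $t\mapsto\sup_{[0,t]}g$ is continuous and piecewise linear, with slope $1$ on the good set and slope $0$ off it. By \eqref{eq:count}, the good levels in $[0,T]$ thus have measure at least
\begin{equation}\label{eq:goodmeasure}
 g(T)\ge(1-\theta)T-C .
\end{equation}

Let $t$ be good, with $j=j(t)\ge1$. For $0\le i<j$ and $\tau<t_{i+1}$ we have $t-\theta j\ge g(\tau)\ge\tau-\theta i$. Hence
\begin{equation}\label{eq:gap}
 t-t_{i+1}\ge\theta(j-i)\quad\text{for }0\le i<j,\qquad\text{and in particular}\quad t\ge\theta j .
\end{equation}
Split $S_s$ into the sets $Y_0=\{v\le t_1\}$, $Y_i=\{t_i<v\le t_{i+1}\}$ for $0<i<j$, and $Y_j=\{v>t_j\}$. By \eqref{eq:gap}, $\psi_t\le e^{-\gamma\theta(j-i)}$ on $Y_i$. Since $\gamma\theta=n-2+\frac14$, it follows from \eqref{eq:kappa} and \eqref{eq:tj} that
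\begin{equation}\label{eq:Kbound}
 \int_{S_s}\psi_tK^{n-1}\le e\sum_{i=0}^je^{-\gamma\theta(j-i)}\kappa_i=e\cdot e^{-(n-2)j}\eps_j .
\end{equation}

\emph{Step 3: selection of levels.} Let $\mathcal G_j$ be the set of good $t\in[0,T]$ with $j(t)=j$, and let $D_j$ be its measure. By \eqref{eq:gap}, $\mathcal G_j$ is empty when $j>2T$. Put $\delta=(1-\theta)/4$ and $\mathcal J=\{j\ge1:D_j\ge\delta\}$. The indices $j\ge0$ outside $\mathcal J$ contribute at most $t_1+2\delta T$ to $\sum_jD_j$. So \eqref{eq:goodmeasure} implies
\begin{equation}\label{eq:Dsum}
 \sum_{j\in\mathcal J}D_j\ge\delta T\qquad\text{for all large }T.
\end{equation}
As $\mathcal G_j\subset[t_j,t_{j+1})$, the set $\mathcal G_j'=\{t\in\mathcal G_j:t_{j+1}-t\ge D_j/2\}$ has measure at least $D_j/2$.

\emph{Step 4: the estimate at a selected level.} Let $j\in\mathcal J$ and $t\in\mathcal G_j'$. By \eqref{eq:tj}, we may apply \eqref{eq:trudinger} to $\zeta=\min((v-t)^+,\Delta)$, with $\Delta=t_{j+1}-t$ and $\lambda=e^{j+1}$. Since $\psi_t=1$ on $\{v>t\}$, this gives
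\begin{equation}\label{eq:Flower}
 F\gtrsim e^{-(n-2)j}D_j^{n-1}\gtrsim e^{-(n-2)j}.
\end{equation}
Moreover $e^{-\gamma t}\le e^{-(n-2)j}$ by \eqref{eq:gap}. The last term of \eqref{eq:cacc} can therefore be absorbed, and $E\lesssim F$. We claim that
\begin{equation}\label{eq:EH}
 EH\lesssim j^{1/2}F .
\end{equation}
If $E\ge Me^{-(n-2)j}$, then $H^2\le(n-2)j$, and \eqref{eq:EH} follows from $E\lesssim F$. Otherwise we use that $\xi\mapsto\xi(\log(M/\xi))^{1/2}$ increases on $(0,M/e]$. This gives $EH\lesssim j^{1/2}e^{-(n-2)j}$, and \eqref{eq:EH} follows from \eqref{eq:Flower}.

By H\"older's inequality, $F^n\le(\partial_sE)^{n-1}\int_{S_s}\psi_tK^{n-1}<\infty$. Together with \eqref{eq:EH}, \eqref{eq:Flower}, and \eqref{eq:Kbound}, this yields
\[
 -\partial_sH\gtrsim\frac{\partial_sE}{j^{1/2}F}\ge j^{-\frac12}\bigg(\frac{F}{\int_{S_s}\psi_tK^{n-1}}\bigg)^{\frac1{n-1}}\gtrsim\frac{D_j}{b_j}.
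\]

Finally, we integrate over the disjoint sets $\mathcal G_j'$. By the Cauchy--Schwarz inequality and \eqref{eq:Dsum},
\[
 \int_0^T-\partial_sH\,dt\gtrsim\sum_{j\in\mathcal J}\frac{D_j^2}{b_j}\ge\frac{(\delta T)^2}{\sum_{1\le j\le2T}b_j}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:light}]
Only the case $n\ge3$ remains. By \eqref{eq:trivial}, $H(t,s_0)\lesssim(1+t)^{1/2}$. Hence, for $T\ge1$,
\[
 \int_{s_0}^{s_1}\Big(T^{-3/2}\int_0^T-\partial_sH(t,s)\,dt\Big)ds\le T^{-3/2}\int_0^TH(t,s_0)\,dt\le C .
\]
Take $T=T_m$ from Lemma \ref{lem:sum}. By Lemma \ref{lem:slice}, the expression in parentheses tends to infinity for almost every $s\in(s_0,s_1)$ such that $S_s$ contains a zero of $f$. By Fatou's lemma, these radii form a null set. Since $s_0$ and $s_1$ were arbitrary, the proposition follows.
\end{proof}

\section{Positivity of the degree and the single-value theorem}

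\begin{lem}\label{lem:degree}
Let $f\in W^{1,n}_\loc(\Omega,\R^n)$ be continuous and satisfy \eqref{eq:value} with $y_0=0$, and assume \textup{(H2)}. Let $U$ be a non-empty open subset of a ball $B\Subset\Omega$, with $0\notin f(\partial U)$. Then $\deg(f,0,U)\ge0$, and the inequality is strict if $f$ has a zero in $U$.
\end{lem}

\begin{proof}
Let $d=\deg(f,0,U)$, $\eps=\min_{\partial U}|f|$, and $\varphi=\one_U\log^+(\eps/|f|)$. By \eqref{eq:degree} and dominated convergence,
\[
 \int_{\{a<\varphi<b\}}\frac{J_f}{|f|^n}=d\,\cH^{n-1}(\Sph^{n-1})\,(b-a)\qquad\text{for }0\le a<b<\infty .
\]
By \eqref{eq:log}, the left side is at least $-\int_UA$. Letting $b\to\infty$ shows that $d\ge0$.

Suppose that $d=0$. Then the same identity and \eqref{eq:log} show that each truncation $\min(\varphi,N)$ satisfies \eqref{eq:bands}. The truncations are continuous, vanish on $\partial U$, and lie in $W^{1,n}(U)$, so they belong to $W^{1,n}(\R^n)$. Proposition \ref{prop:Linfty} bounds them independently of $N$. Thus $f$ has no zero in $U$.
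\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Corollary \ref{cor:cont} we may take $f$ continuous. Suppose that $f\not\equiv0$ and $f(x_0)=0$. Proposition \ref{prop:light} provides arbitrarily small balls $B$ centered at $x_0$ with $0\notin f(\partial B)$. By Lemma \ref{lem:degree}, $\deg(f,0,B)\ge1$. The degree is locally constant in the target point, so $f(B)$ is a neighborhood of $0$.

Let $x_1,\dots,x_N$ be distinct zeros in such a ball $B$. Using Proposition \ref{prop:light} again, choose balls $B^i\Subset B$ centered at $x_i$, with disjoint closures and with no zeros on their boundaries. Additivity of the degree and Lemma \ref{lem:degree} give
\[
 \deg(f,0,B)=\sum_{i=1}^N\deg(f,0,B^i)+\deg\Big(f,0,B\setminus\bigcup_i\overline{B^i}\Big)\ge N .
\]
Thus $B$ contains only finitely many zeros, and $x_0$ is isolated. For small $B$ the positive integer $\deg(f,0,B)$ is the local index at $x_0$.
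\end{proof}

\section{Counterexamples}

We start with the exponent in (H2), for which a familiar type of radial example suffices; compare \cite{DKO,KO1}.

\begin{ex}\label{ex:mu}
On a small ball centered at the origin, let $\lambda=\log(1/|x|)$ and $f(x)=e_1/\log\lambda$, with $f(0)=0$. This map is continuous and in $W^{1,n}$, and its image lies in a line. It satisfies \eqref{eq:value} with $y_0=0$, with any $K$, and with $\Sigma=(|x|\lambda\log\lambda)^{-n}$. Let $p,q\in(1,\infty)$ be conjugate exponents, and let $a,b\ge0$ satisfy $a/p+b/q=n-1$. Then $\Sigma=KA$, where
\begin{align*}
 K&=\big(|x|^n\lambda^{a+1}\log^n\lambda\big)^{-1/p}\in L^p\log^aL,\\
 A&=\big(|x|^n\lambda^{b+1}\log^n\lambda\big)^{-1/q}\in L^q\log^bL .
\end{align*}
Both factors are radially decreasing and $\Sigma\lambda^{n-1}$ is integrable, so $I_{n-1}$ is finite. Hence Theorem \ref{thm:main} fails for $\mu=n-1$, and Corollary \ref{cor:cases}(b) is sharp. For (a), take $p=n-1$ and $b=0$. For (c), (d), and (e), take instead $K=1$, $K=\lambda$, and $K=\Sigma$, respectively.
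\end{ex}

In the rest of the section $n\ge3$. Implicit constants depend only on $n$, and on $\alpha$ or $\omega$ where these occur.

\subsection{Logarithmic coordinates and reflection}\label{sec:coords}

For $d\ge2$ let $\Half^d=\{x\in\R^d:x_d\le0\}$ and $\|x\|=\max_{i<d}|x_i|+|x_d|$. Define
\[
 \cL_d(x)=\frac x{\|x\|}+\log\frac1{\|x\|}\,e_d,\qquad x\in\Half^d\setminus\{0\}.
\]
The set $\Half^d\cap\{\|x\|=1\}$ is a Lipschitz graph over $[-1,1]^{d-1}$, and $\cL_d$ sends the ray through a point of this graph to the vertical line through the same point. So $\cL_d$ is a locally bi-Lipschitz homeomorphism onto the \emph{beam} $[-1,1]^{d-1}\times\R$, and it takes $\partial\Half^d\setminus\{0\}$ onto the boundary of the beam. If $\ell$ is the last coordinate of $\cL_d(x)$, then
\begin{equation}\label{eq:L}
 |x|\approx e^{-\ell},\qquad|D\cL_d|\lesssim e^\ell,\qquad J_{\cL_d}=\|x\|^{-d}\approx e^{d\ell}.
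\end{equation}

Let $\iota$ be the reflection of $\R^n$ in the hyperplane $\Pi=\partial\Half^n$. In both constructions we define a locally Lipschitz map $f$ only on
\[
 \Omega_0^-=\{(x,z)\in\Omega_0:x\in\Half^{n-1}\setminus\{0\}\}.
\]
We then check that $f$ maps $\{x_{n-1}=0\}$ into $\Pi$, that $Df$ is bounded, that $f\to0$ uniformly as $x\to0$, and that $J_f$ is nonzero and of one sign a.e. Given this, we extend $f$ by reflecting in $\{x_{n-1}=0\}$ and in $\Pi$, and set $f(0,z)=0$. The extension is Lipschitz on $\Omega_0$ and obeys the reflected distortion bound. Replacing $z$ by $3-z$ if necessary makes its Jacobian positive.

\subsection{A collapsed segment}

We need a family of branched covers of the sphere whose mesh changes shape while keeping its volume.

\begin{lem}\label{lem:mesh}
There is a locally Lipschitz map $P\colon[0,\infty)\times\R\times\R^{n-2}\to\Sph^{n-1}$ such that $P(\tau,p,\eta)\in\Pi$ whenever some coordinate of $\eta$ is an integer, and such that, almost everywhere,
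\begin{gather*}
 |\partial_\tau P|\lesssim1,\qquad|\partial_pP|\lesssim3^{-(n-2)\tau},\qquad|D_\eta P|\lesssim3^\tau,\\
 \det(P,\partial_pP,D_\eta P)\gtrsim1 .
\end{gather*}
\end{lem}

\begin{proof}
Let $d=n-1$ and $Q=[0,1]^d$. For a Lipschitz map $V\colon\R^d\to\Sph^d$ write $J_V=\det(V,DV)$. Call $V$ \emph{symmetric} if $V\circ r=\iota\circ V$ for the reflection $r$ in every hyperplane $\{\xi_i=m\}$, $m\in\Z$. A symmetric map sends these hyperplanes into $\Pi$ and is $2$-periodic in each variable. Conversely, a Lipschitz map $Q\to\Sph^d$ that sends $\partial Q$ into $\Pi$ has a unique symmetric extension, with the same bounds for the derivative and the Jacobian.

Write $V_0\sim V_1$ if these maps are joined by symmetric maps $V_\tau$, $0\le\tau\le1$, that are jointly Lipschitz in $(\tau,\xi)$ and satisfy $J_{V_\tau}\ge c>0$ a.e. This relation is transitive. It is preserved by precomposition with a diagonal matrix whose diagonal entries are positive integers.

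Let $\Gamma$ be the bi-Lipschitz map of $Q$ onto the closed unit ball that moves the center of $Q$ to the origin and rescales each ray linearly. Follow $\Gamma$ by the inverse stereographic projection onto a hemisphere bounded by $\Pi$, choosing the hemisphere that makes the Jacobian positive. Let $\cZ$ be the symmetric extension of this map.

Fix $2\le i\le d$, and display only the variables $\xi_1$ and $\xi_i$. We claim that
\begin{equation}\label{eq:swap}
 \cZ(3\xi_1,\xi_i)\sim\cZ(\xi_1,3\xi_i).
\end{equation}
Let $O_\tau$ be the rotation by the angle $\pi\tau/2$ in the coordinates $1$ and $i$, acting on $\R^d$ or on $\R^n$. With $V_0(\xi)=\cZ(3\xi_1,\xi_i)$, put
\[
 V_\tau=O_\tau^{-1}\circ V_0\circ\Gamma^{-1}\circ O_\tau\circ\Gamma\qquad\text{on }Q .
\]
These maps send $\partial Q$ into $\Pi$, and their symmetric extensions show that $V_0\sim V_1$. The map $\Gamma^{-1}\circ O_1\circ\Gamma$ is $(\xi_1,\xi_i)\mapsto(1-\xi_i,\xi_1)$. The identity $\cZ(1-\xi_i,\xi_1)=O_1\cZ(\xi_1,\xi_i)$ holds on $Q$, and hence everywhere, as both sides are symmetric. By periodicity,
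\[
 V_1(\xi)=O_1^{-1}\cZ(3-3\xi_i,\xi_1)=O_1^{-1}\cZ(1-3\xi_i,\xi_1)=\cZ(\xi_1,3\xi_i),
\]
which proves \eqref{eq:swap}.

Now write $\xi=(p,\eta)$. Applying \eqref{eq:swap} for $i=2,\dots,d$ in turn, we get $\cZ(3^{n-2}p,\eta)\sim\cZ(p,3\eta)$. Let $W_\tau$ be a family that realizes this relation, and set
\[
 P(m+\tau,p,\eta)=W_\tau\big(3^{-(n-2)(m+1)}p,\,3^m\eta\big),\qquad m=0,1,\dots,\quad0\le\tau\le1 .
\]
At an integer parameter $m$, both definitions give $\cZ(3^{-(n-2)m}p,3^m\eta)$. The linear map inside $W_\tau$ has determinant $3^{2-n}$, and the stated bounds follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:collapse}]
For $(x,z)\in\Omega_0^-$ let $(\eta,\ell)=\cL_{n-1}(x)\in[-1,1]^{n-2}\times\R$. By taking $r_0$ small we make $\ell$ as large as we need. Define
\[
 \phi=\ell^z,\qquad\tau=\log_3\phi,\qquad p=\ell\phi^{n-1},\qquad u=\ell\phi,
\]
and
\[
 f(x,z)=e^{-u}P(\tau,p,\eta).
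\]
If $x_{n-1}=0$, then some coordinate of $\eta$ is $\pm1$, and so $f\in\Pi$.

By Lemma \ref{lem:mesh}, in the variables $(\eta,\ell,z)$ the derivatives of $f$ with respect to $\eta$ and $\ell$ are $O(e^{-u}\phi)$, and the derivative with respect to $z$ is $O(e^{-u}\phi\,\ell\log\ell)$. By \eqref{eq:L},
\begin{equation}\label{eq:Df1}
 |Df|\lesssim e^{-u}\phi\,e^\ell .
\end{equation}
Since $u\ge\ell^2\ge\phi$, the derivative is bounded, and $f\to0$ as $x\to0$.

To compute the Jacobian, we use $(\tau,p,\eta)$ as coordinates. The map $(\ell,z)\mapsto(\tau,p)$ is a diffeomorphism onto its image, with determinant $-\phi^{n-1}\log_3\ell$. In the new coordinates $u=3^{-(n-2)\tau}p$. All derivatives of $P$ are tangent to the sphere, so $\det(\partial_\tau P,\partial_pP,D_\eta P)=0$. Hence
\begin{align*}
 e^{nu}\det(\partial_\tau f,\partial_pf,D_\eta f)
 &=-\partial_\tau u\,\det(P,\partial_pP,D_\eta P)+\partial_pu\,\det(P,\partial_\tau P,D_\eta P)\\
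 &\ge c\,u-C\phi^{2-n}\phi^{n-2}\gtrsim u .
\end{align*}
Thus $J_f$ has one sign, and
\begin{equation}\label{eq:Jf1}
 |J_f|\gtrsim e^{-nu}\,u\,\phi^{n-1}(\log\ell)\,e^{(n-1)\ell}=e^{-nu}\phi^ne^{(n-1)\ell}\,\ell\log\ell .
\end{equation}
By \eqref{eq:Df1} and \eqref{eq:Jf1}, $|Df|^n/|J_f|\lesssim e^\ell/(\ell\log\ell)$. As $|x|\approx e^{-\ell}$, the extension described in Section \ref{sec:coords} is the required map.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:test}]
If \eqref{eq:div} holds, apply Theorem \ref{thm:main} with $\Sigma\equiv0$ at every value $y_0$. If it fails, take the map of Theorem \ref{thm:collapse} and write $\lambda=\log(1/|x|)$. Then $L_1(K)\approx\lambda$ and $L_2(K)\approx\log\lambda$. A gauge takes comparable values at comparable points, so
\[
 \int_{\Omega_0}\Phi_\omega(K)\lesssim\int_e^\infty\frac{\omega(\log\lambda)}{\lambda\log\lambda}\,d\lambda=\int_1^\infty\frac{\omega(t)}t\,dt<\infty .
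\]
This map is nonconstant and is not discrete.
\end{proof}

\subsection{A mapping that is not open}

Let $\ell_j=4^j$ and $q_j=e^{-\ell_j}e_1$ for $j\ge1$. For $d\ge2$, write the points of $\R^d$ as $(b,\eta,\ell)\in\R\times\R^{d-2}\times\R$, and put $t=(b-1)^+$. Given lengths $T_j\in(0,\infty]$, the associated \emph{comb} is the union of the beam $[-1,1]^{d-1}\times\R$ and the \emph{teeth}
\[
 \big\{(b,\eta,\ell)\in\R^d:1\le b\le1+T_j,\ \eta\in[-1,1]^{d-2},\ |\ell-\ell_j|\le1\big\}.
\]

\begin{lem}\label{lem:comb}
There is a locally bi-Lipschitz homeomorphism $h$ of the set $\Half^d\setminus(\{0\}\cup\{q_j:T_j=\infty\})$ onto the comb, under which the points of $\partial\Half^d$ correspond to the boundary of the comb. With $(b,\eta,\ell)=h(x)$, we have $|x|\approx e^{-\ell}$. For a.e.\ $x$, we have $J_h(x)>0$, and all singular values of $Dh(x)$ are comparable to $e^{\ell+t}$. The constants depend only on $d$.
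\end{lem}

\begin{proof}
On the pyramid $\Delta=\{x\in\Half^d:\|x\|\le1\}$, with the origin removed if $T=\infty$, define
\[
 \Psi_T(x)=\frac x\rho+\log\frac1\rho\,e_d,\qquad\rho=\max(\|x\|,e^{-T}).
\]
This map agrees with $\cL_d$ where $\|x\|\ge e^{-T}$, and it is a similarity on the rest of $\Delta$. It fixes the points with $\|x\|=1$, and is a homeomorphism onto $\Delta\cup([-1,1]^{d-1}\times[0,T])$, where $[0,\infty]$ is read as $[0,\infty)$. The base of $\Delta$ goes to the sides and the top of the added box. The Jacobian is $\rho^{-d}$, and the singular values are comparable to $1/\rho$. The positive part of the last coordinate of $\Psi_T$ differs from $\log(1/\rho)$ by at most $1$.

Place in the beam an isometric copy of $\Delta$ with apex $(0,0,\ell_j)$, whose base is the face $\{b=1\}$ of the $j$th tooth. These copies are disjoint, and the center of the $j$th base is $\cL_d(q_j)$. Let $h$ be $\cL_d$ followed by the map that acts as $\Psi_{T_j}$ on the $j$th copy and as the identity elsewhere. This second map changes $\ell$ by at most $2$, so the estimates follow from \eqref{eq:L}.
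\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:notopen}]
\emph{Step 1: a map that omits the points $q_j$.} Let $\cC\subset\R^{n-1}$ be the comb whose teeth are all infinite. Since $n\ge3$, the corresponding comb in $\R^n$ has at least one $\eta$-coordinate. We move one of these to the last place and call it $\sigma$. This identifies the comb in $\R^n$ with $\cC\times[-1,1]$.

Let $\mathcal F\colon\cC\times[-1,1]\to\Half^n$ be the inverse of the map of Lemma \ref{lem:comb} with $d=n$. It sends the faces $\{\sigma=\pm1\}$ into $\Pi$. We may therefore extend it to $\cC\times\R$ by requiring that $\mathcal F(w,2m-\sigma)=\iota\mathcal F(w,\sigma)$ for all odd integers $m$. The extension is locally Lipschitz, and its Jacobian has one sign. It omits all the points $q_j$, because they are fixed by $\iota$. It maps $\partial\cC\times\R$ and $\cC\times\{1\}$ into $\Pi$. Finally, $|\mathcal F|\approx e^{-\ell}$, and the singular values of $D\mathcal F$ are comparable to $e^{-\ell-t}$.

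\emph{Step 2: the construction.} Let $\cC'\subset\R^{n-1}$ be the comb with $T_j=\ell_j$, and let $h\colon\Half^{n-1}\setminus\{0\}\to\cC'$ be given by Lemma \ref{lem:comb}. For $(b,\eta,\ell)\in\cC'$ with $\ell>1$, and for $1<z<2$, define
\[
 \Lambda(b,\eta,\ell,z)=
 \begin{cases}
  (b,\ \eta,\ \ell,\ 1+z\ell)&\text{on the beam},\\
  \big(1+zt,\ \eta,\ \ell,\ 1+z\ell(1-t/\ell_j)\big)&\text{on the $j$th tooth}.
 \end{cases}
\]
The two formulas agree when $b=1$, and $\Lambda$ takes its values in $\cC\times\R$. Its derivatives with respect to $(b,\eta,\ell)$ are bounded, and $|\partial_z\Lambda|\lesssim\ell$. Its Jacobian is $\ell$ on the beam, and on the $j$th tooth it is
\[
 \det\begin{pmatrix}z&t\\-z\ell/\ell_j&\ell(1-t/\ell_j)\end{pmatrix}=z\ell .
\]
Take $r_0$ so small that the coordinate $\ell$ of $h(x)$ exceeds $1$ when $|x|<r_0$, and set
\[
 f(x,z)=\mathcal F\big(\Lambda(h(x),z)\big),\qquad(x,z)\in\Omega_0^- .
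\]
The map $\Lambda$ sends the tips $\{t=\ell_j\}$ of the teeth into $\cC\times\{1\}$, and the rest of $\partial\cC'$ into $\partial\cC\times\R$. Hence $f\in\Pi$ when $x_{n-1}=0$. Also $|f|\approx|x|$, and $f$ omits every $q_j$.

\emph{Step 3: the distortion.} The map $(x,z)\mapsto\Lambda(h(x),z)$ is locally Lipschitz with a.e.\ positive Jacobian. Its preimages of null sets are therefore null, and the chain rule applies a.e. Let $\ell$ and $t$ refer to the point $h(x)$. Then $J_f$ has one sign, and
\[
 |Df|\lesssim e^{-\ell-zt}\,e^{\ell+t}\le1,\qquad|J_f|\gtrsim e^{-n(\ell+zt)}\,\ell\,e^{(n-1)(\ell+t)} .
\]
We may thus take $K=Ce^{\ell+t}/\ell$. Since $t\le\ell+1$ on the relevant part of $\cC'$, we have $\log(e+K)\lesssim\ell$. We change variables by $w=h(x)$, for which $J_h\approx e^{(n-1)(\ell+t)}$. The $j$th tooth has volume comparable to $\ell_j$, so for $0\le\alpha<n-2$
\begin{align*}
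 \int_{\Omega_0^-}K^{n-1}\log^\alpha(e+K)&\lesssim\int_{\cC'\cap\{\ell>1\}}\ell^{\,\alpha+1-n}\,dw\\
 &\lesssim\int_1^\infty\ell^{\,\alpha+1-n}\,d\ell+\sum_{j\ge1}\ell_j^{\,\alpha+2-n}<\infty .
\end{align*}

The extension described in Section \ref{sec:coords} is Lipschitz and vanishes on the segment $\{0\}\times(1,2)$. It still omits the points $q_j\in\Pi$, and these converge to $0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ba} J.~M. Ball, \emph{Global invertibility of Sobolev functions and the interpenetration of matter}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{88} (1981), 315--328.

\bibitem{BeS} P. Bella and M. Sch\"affner, \emph{Local boundedness and Harnack inequality for solutions of linear nonuniformly elliptic equations}, Comm. Pure Appl. Math. \textbf{74} (2021), 453--477.

\bibitem{BS} C. Bennett and R. Sharpley, \emph{Interpolation of operators}, Academic Press, 1988.

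\bibitem{Bj} J. Bj\"orn, \emph{Mappings with dilatation in Orlicz spaces}, Collect. Math. \textbf{53} (2002), 303--311.

\bibitem{DKO} A. Dole\v zalov\'a, I. Kangasniemi, and J. Onninen, \emph{Mappings of generalized finite distortion and continuity}, arXiv:2210.14141.

\bibitem{DP} D. Drasin and P. Pankka, \emph{Sharpness of Rickman's Picard theorem in all dimensions}, Acta Math. \textbf{214} (2015), 209--306.

\bibitem{DS} S. Dutta and A. Schl\"omerkemper, \emph{Existence of homeomorphic minimizers via mappings of finite distortion in compressible magnetoelasticity}, arXiv:2608.13323.

\bibitem{FG} I. Fonseca and W. Gangbo, \emph{Degree theory in analysis and applications}, Oxford University Press, 1995.

\bibitem{HK} S. Hencl and P. Koskela, \emph{Mappings of finite distortion: discreteness and openness for quasi-light mappings}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{22} (2005), 331--342.

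\bibitem{HM} S. Hencl and J. Mal\'y, \emph{Mappings of finite distortion: Hausdorff measure of zero sets}, Math. Ann. \textbf{324} (2002), 451--464.

\bibitem{HR} S. Hencl and K. Rajala, \emph{Optimal assumptions for discreteness}, Arch. Ration. Mech. Anal. \textbf{207} (2013), 775--783.

\bibitem{IS} T. Iwaniec and V. \v Sver\'ak, \emph{On mappings with integrable dilatation}, Proc. Amer. Math. Soc. \textbf{118} (1993), 181--188.

\bibitem{KO1} I. Kangasniemi and J. Onninen, \emph{A single-point Reshetnyak's theorem}, arXiv:2202.06917.

\bibitem{KO2} I. Kangasniemi and J. Onninen, \emph{Continuity for Sobolev mappings with null Lagrangian bounds}, arXiv:2509.20326.

\bibitem{KOZ} I. Kangasniemi, J. Onninen, and Y. Zhu, \emph{Values of finite distortion: Reshetnyak's theorem, the Liouville theorem, and the Lusin (N) -property}, arXiv:2602.03254.

\bibitem{MV} J.~J. Manfredi and E. Villamor, \emph{An extension of Reshetnyak's theorem}, Indiana Univ. Math. J. \textbf{47} (1998), 1131--1145.

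\bibitem{OZ} J. Onninen and X. Zhong, \emph{Mappings of finite distortion: a new proof for discreteness and openness}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{138} (2008), 1097--1102.

\bibitem{Re} Yu.~G. Reshetnyak, \emph{Space mappings with bounded distortion}, Transl. Math. Monogr. 73, Amer. Math. Soc., 1989.

\bibitem{Ri} S. Rickman, \emph{The analogue of Picard's theorem for quasiregular mappings in dimension three}, Acta Math. \textbf{154} (1985), 195--242.

\bibitem{Tr} N.~S. Trudinger, \emph{On imbeddings into Orlicz spaces and some applications}, J. Math. Mech. \textbf{17} (1967), 473--483.

\bibitem{Zo} V.~A. Zorich, \emph{A theorem of M.~A. Lavrent'ev on quasiconformal space maps}, Mat. Sb. \textbf{74} (1967), 417--433.

\end{thebibliography}

\end{document}
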